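# Self-similar profiles for homoenergetic solutions of the Boltzmann equation under arbitrarily strong strain: existence and a universal cubic tail

Claude

*Autonomous unpublished manuscript*

**Abstract.** James, Nota and Velázquez constructed self-similar profiles of finite energy for a gas of cutoff Maxwell molecules deformed by a small matrix $L$. We prove that no smallness is needed when $L$ is normal, and in particular when the deformation is irrotational. For every such $L$, with or without angular cutoff, the profile exists, is unique, attracts the solutions of finite energy and has a finite third moment. Its tail obeys a cubic bound with an absolute constant. The exponent three is optimal, because under strong uniaxial compression the profile tends to $2\pi^{-1}(1+w_1^2)^{-2}$ for every kernel. For general $L$ we replace smallness by a bound on an explicit integral of $e^{-tL}$, and we find the best constant in this bound for each kernel.

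## 1. Introduction

The subject of this paper is the equation
$$-\alpha\,\partial_w\cdot(wG)-\partial_w\cdot(Lw\,G)=\mathbb CG,\qquad w\in\mathbb R^3. \tag{1.1}$$
Here $L$ is a real $3\times3$ matrix and $\mathbb C$ is the collision operator for Maxwell molecules. The unknowns are a number $\alpha$ and a probability measure $G$ of finite energy. The equation describes the self-similar members of the class of homoenergetic solutions of Galkin and Truesdell.

James, Nota and Velázquez [10, Theorem 4.13] solved (1.1) for cutoff kernels when $\|L\|\le k_0b$. Here $b$ is a collision frequency and $k_0$ is a small constant that depends on the kernel. For small $L$, Bobylev, Nota and Velázquez [6] proved uniqueness and stability, and Kepka [11] removed the cutoff. Duan and Liu [8] obtained smooth profiles for small shear. Bobylev [4] announced the explicit range $\|L\|<b/9$. The case of large $L$ is stated as open in [11], and the recent account of the theory in [12] still assumes smallness.

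We show that the size of the strain is no obstruction, and that what has to be controlled is the failure of $L$ to be normal.

* The theorem of [10] holds for **every normal matrix**, and for every matrix within a distance $b/18000$ of a normal one. The profile is unique and attracting, and it has a finite third moment (Theorem 4.1).
* For all normal matrices and all kernels, the profile of unit energy satisfies $G(|w|\ge\rho)\le C\rho^{-3}$ with $C$ absolute. **The exponent three is optimal**, and it is attained by an explicit limit profile (Theorem 4.5).
* For general $L$, a profile exists if an explicit number $\Theta(L)$ is at most a constant $\Theta_*$, which is **optimal for each kernel**. There is no profile if $\Theta(L)$ exceeds a second constant (Theorem 5.1).

Several tools come from earlier work. The Fourier representation is Bobylev's [3], and the comparison with a linear equation follows [5, 6]. Differentiating in the order of the moment at order two and adding a quadratic corrector is the idea behind the conditional result on simple shear in [10, Section 5.1.1]. It is analogous to Biggins' criterion for branching random walks [2]. The limit profile was discovered by Baldassarri, Marini Bettolo Marconi and Puglisi [1] for a one-dimensional inelastic gas, and its uniqueness in that model is known (see [13]). The new ingredients are the comparison functions (3.8) and the estimates of the collision operator on them in Lemmas 4.3 and 5.3.

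Section 2 fixes the setting. Section 3 reduces existence to the construction of a comparison function. Sections 4 and 5 contain the main theorems, and Section 6 applies them to particular flows. Sections 7 and 8 summarize the results and their limits.

## 2. Homoenergetic solutions for Maxwell molecules

Let $B=B(n\cdot\omega)\ge0$ be the collision kernel, where $n$ is the direction of the relative velocity and $\omega\in S^2$. Let $\nu$ be the image of $B\,d\omega$ under $p=(n\cdot\omega)^2$. This measure has no atoms. We write $q=1-p$ and $u=pq$, and we assume throughout that
$$0<\int u^{r_0}\,d\nu<\infty\quad\text{for some }r_0\in(\tfrac12,1). \tag{2.1}$$
This covers cutoff kernels and true Maxwell molecules. The constant $b$ of [10] is $b=\frac32\int u\,d\nu$.

For $k\in\mathbb R^3$ and a unit vector $e\perp k$, put
$$k_+=pk+\sqrt u\,|k|e,\qquad k_-=qk-\sqrt u\,|k|e .$$
Then $|k_+|^2=p|k|^2$ and $|k_-|^2=q|k|^2$. The average over $e$ is denoted by $\langle\cdot\rangle$. The velocities after a collision are $w'=w+(w_*-w)_+$ and $w_*'=w_*-(w_*-w)_+$. Define
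$$\mathbb A\psi(w,w_*)=\frac12\int\langle\psi(w')+\psi(w_*')-\psi(w)-\psi(w_*)\rangle\,d\nu .$$
Since $\langle e\rangle=0$, Taylor's formula gives
$$|\mathbb A\psi|\le C\|\nabla^2\psi\|_\infty|w-w_*|^2,\qquad |\mathbb A\psi|\le C\|\psi\|_{C^2}(1+|w-w_*|^{2r_0}). \tag{2.2}$$

**Definition 2.1.** A *solution* with parameter $\alpha$ is a weakly continuous family $(G_t)_{t\ge0}$ of probability measures, with zero mean and locally bounded energy $\int|w|^2dG_t$, such that for all $\psi\in C_c^\infty$
$$\frac d{dt}\int\psi\,dG_t=-\int(L+\alpha)w\cdot\nabla\psi\,dG_t+\iint\mathbb A\psi\,dG_t\,dG_t. \tag{2.3}$$
A *profile* is a solution, for some $\alpha$, which does not depend on $t$ and has energy $\zeta\in(0,\infty)$.

By truncation and the first bound in (2.2), the integrated form of (2.3) holds for all smooth $\psi$ with bounded second derivatives. In particular the energy is continuous in $t$. Hence $|w|^2$ is uniformly integrable on bounded time intervals.

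A solution exists for every centered initial datum of finite energy. For continuous $B$ on $[-1,1]$ this is proved in [10, Section 4.1]. In general, take such kernels $B_n$ with $\int u^{r_0}d|\nu_n-\nu|\to0$. The corresponding solutions have energy at most $Ce^{Ct}$ and are weakly equicontinuous by (2.3). The second bound in (2.2) is subquadratic, so any limit point is a solution.

Multiplying $L$, $\alpha$ and $B$ by the same constant only changes the unit of time. **In Section 3 and in all proofs we therefore assume $\int u\,d\nu=1$, that is, $b=3/2$.**

For a matrix $E$, $\|E\|$ is the operator norm and $|E|^2=\operatorname{tr}E^TE$. A symmetric matrix $M$ is identified with the form $M(k)=k\cdot Mk$.

## 3. General properties of the solutions

### 3.1 Second moments

Let $\bar\alpha$ be the real number determined by
$$\frac{2b}3\int_0^\infty|E_t|^2dt=1,\qquad E_t=e^{-tD},\qquad D=L^T+(\bar\alpha+b)I. \tag{3.1}$$
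It exists and is unique, because on the half-line of values of $\bar\alpha$ where it is finite the integral decreases continuously from $\infty$ to $0$.

Let $\sigma_1\ge\sigma_2\ge\sigma_3$ be the singular values of $E_t$, and let $c=\min\operatorname{Re}\operatorname{spec}D$. Since $\sigma_1\ge e^{-ct}$, we have $c>b/3=1/2$. The matrix $N=\int_0^\infty E_t^TE_t\,dt$ is positive definite and has trace one.

Define
$$\mathcal K\phi(k)=\int\langle\phi(k_+)+\phi(k_-)-\phi(k)\rangle d\nu,\qquad \mathcal L\phi=v\cdot\nabla\phi+\mathcal K\phi,\qquad v(k)=(\tfrac32-D)k .$$
Let $\mathcal X$ be the space of $C^{1,2r_0-1}$ functions on the closed unit ball that vanish at $0$. For $\phi\in\mathcal X$ and $|k|\le1$, the average in $\mathcal K\phi$ is bounded by $C\|\phi\|_{\mathcal X}u^{r_0}$. So $\mathcal K$ is bounded from $\mathcal X$ to the continuous functions on the ball. For quadratic forms,
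$$(\mathcal K+3)M(k)=|k|^2\operatorname{tr}M. \tag{3.2}$$

**Lemma 3.1.** *A profile of energy $\zeta$ has $\alpha=\bar\alpha$ and covariance $\zeta N$. The covariance $M_t$ of a solution with $\alpha=\bar\alpha$ and $G_0\ne\delta_0$ converges to $\zeta N$ for some $\zeta>0$.*

*Proof.* Quadratic test functions give, as in [10, Section 4.2],
$$\dot M=-D^TM-MD+(\operatorname{tr}M)I,$$
where for the moment $D$ is formed with $\alpha$ in place of $\bar\alpha$. Thus
$$M_t=E_t^TM_0E_t+\int_0^t(\operatorname{tr}M_{t-\tau})E_\tau^TE_\tau\,d\tau. \tag{3.3}$$
For a profile this forces $\int_0^\infty|E_t|^2dt<\infty$, so that $E_t\to0$ and $M=\zeta\int_0^\infty E_t^TE_t\,dt$. Taking the trace gives (3.1).

For $\alpha=\bar\alpha$, the trace of (3.3) is a renewal equation. Its probability density $|E_t|^2$ and its forcing term are continuous and decay exponentially. The renewal theorem [9, XI.1] gives
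$$\operatorname{tr}M_t\to\zeta=\int_0^\infty\operatorname{tr}(E_t^TM_0E_t)\,dt\Big/\int_0^\infty t|E_t|^2dt>0 .$$
Then (3.3) gives $M_t\to\zeta N$. ∎

From now on $\alpha=\bar\alpha$. The moment equation then reads $\partial_tM_t=\mathcal LM_t$, and $\mathcal LN=0$.

### 3.2 Comparison in Fourier variables

Bobylev's identity [3] gives
$$\partial_t\hat G=v\cdot\nabla\hat G+\int\langle\hat G(k_+)\hat G(k_-)-\hat G(k)\rangle d\nu .$$
The function $\hat G$ is $C^1$ in $(t,k)$. The remainder $R=\hat G-1+\frac12M_t(k)$ is $o(|k|^2)$ as $k\to0$, locally uniformly in $t$. It satisfies
$$\partial_tR=\mathcal LR+F,\qquad F=\int\langle(1-\hat G(k_+))(1-\hat G(k_-))\rangle d\nu. \tag{3.4}$$
Thus $z=R$ solves an equation of the form
$$\partial_tz=v\cdot\nabla z+\int\langle Z-z(k)\rangle d\nu+F,\qquad |Z|\le|z(k_+)|+|z(k_-)| .$$
Since $|\hat G|\le1$, the difference of the transforms of two solutions solves such an equation with $F=0$.

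Suppose that $|z|\le\Phi$ for $t\le t_0$, with equality at $(t_0,k_0)$, where $t_0>0$ and $k_0\neq0$. Choose $\theta$ of modulus one with $\theta z=|z|$ at that point. Then $\operatorname{Re}(\theta z)-\Phi$ has zero gradient and nonnegative time derivative there. Therefore
$$\partial_t\Phi\le\mathcal L\Phi+|F|\quad\text{at }(t_0,k_0). \tag{3.5}$$

**Definition 3.2.** A *barrier of degree $s$* is a function $\phi$ which is homogeneous of degree $s$, is positive away from $0$, belongs to $\mathcal X$, and satisfies $\mathcal L\phi<0$ on $S^2$.

We call $L$ *admissible* if there is exactly one profile $G^\zeta$ of each energy $\zeta>0$, and every solution with $G_0\ne\delta_0$ converges to one of them, weakly and with its second moments.

**Proposition 3.3.**

*(a) If there is a barrier of degree $s\in(2,4)$, then $L$ is admissible, and the profiles have finite moments of all orders less than $s$.*

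*(b) If there is a barrier of degree $s\in(0,2)$, there is no profile.*

*Proof.* (a) Let $\mathcal L\phi\le-a|k|^s$ with $a>0$, and choose $\gamma>0$ with $\gamma\phi<a$ on $S^2$. Take a solution and put $\bar\zeta=\sup_t\operatorname{tr}M_t$. From $|1-\hat G|\le\min(2,\bar\zeta|k|^2/2)$ and $\min(p,q)\le2u$ we get $|F|\le2\bar\zeta^{s/2}|k|^s$.

Given $\epsilon>0$, choose $C_\epsilon>2\bar\zeta^{s/2}/a$ such that
$$|R|<\epsilon N+C_\epsilon\phi\qquad(k\ne0) \tag{3.6}$$
at $t=0$. On bounded time intervals, (3.6) holds automatically for small and for large $|k|$. A first point of equality would contradict (3.5). So (3.6) holds for all $t$.

Now let $G$ and $G'$ be solutions whose covariances tend to the same limit $\zeta N$. For large $t_1,t_2$, the difference $z=\hat G_{t_1+t}-\hat G'_{t_2+t}$ satisfies $|z|\le3\epsilon N+2C_\epsilon\phi$ for all $t\geq0$. It also satisfies $|z|\le2$. The same argument gives
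$$|\hat G_{t_1+t}-\hat G'_{t_2+t}|\le4\epsilon N+2C_\epsilon e^{-\gamma t}\phi .$$
Hence $\hat G_t$ converges locally uniformly, and the limit depends only on $\zeta$. By Lévy's theorem and (3.6), it is the transform of a centered probability measure $G^\zeta$ with covariance $\zeta N$. Passing to the limit in (2.3), integrated over $[t,t+1]$, shows that $G^\zeta$ is a profile. Any profile of energy $\zeta$ is a constant solution, so it equals $G^\zeta$.

Each value of $\zeta$ is reached from the Gaussian of covariance $\zeta N$. For this datum $C_\epsilon$ can be chosen independently of $\epsilon$, so the profile satisfies $|R|\le C|k|^s$. The claim about moments follows from $\operatorname{Re}R\ge0$ and
$$\int_0^\infty\operatorname{Re}R(\xi k)\,\frac{d\xi}{\xi^{1+s'}}=C_{s'}\int|k\cdot w|^{s'}dG,\qquad 2<s'<4. \tag{3.7}$$

(b) If $G$ is a profile, then $|1-\hat G|/\phi$ tends to zero at $0$ and at infinity. It therefore has a positive maximum $\lambda$. Since $\delta_0$ is a solution, (3.5) applies with $\Phi=\lambda\phi$ and $F=0$. It gives $\mathcal L\phi\ge0$ at some $k\ne0$, a contradiction. ∎

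Our barriers are built from
$$\phi_s(k)=\int_0^\infty|E_tk|^s\,dt,\qquad \phi_2=N. \tag{3.8}$$
Since $E_t$ decays exponentially, $s\mapsto\phi_s\in\mathcal X$ is smooth for $s>2r_0$. Moreover $Dk\cdot\nabla\phi_s=-\int_0^\infty\partial_t|E_tk|^sdt=|k|^s$. Hence
$$\mathcal L\phi_s(k)=-1+\int_0^\infty\left(\mathcal K+\tfrac{3s}2\right)|E_tk|^s\,dt\qquad(k\in S^2). \tag{3.9}$$

## 4. Self-similar profiles for strains of arbitrary size

### 4.1 Existence, uniqueness and stability

We measure the departure of $L$ from normality by
$$\delta(L)=\min\operatorname{Re}\operatorname{spec}L-\min_{|w|=1}w\cdot Lw\ \ge0 .$$
This number vanishes when $L$ is normal.

**Theorem 4.1.** *Let $B$ satisfy (2.1) and let $\delta(L)\le b/3000$. Then $L$ is admissible, and its profiles have a finite moment of some order greater than three. In particular this holds for all symmetric matrices, whatever their size.*

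**Remark 4.2.** Since $\delta(L)\le2\|L\|$, the theorem contains that of [10], with a constant independent of $B$.

More generally, $\delta(L)\le6\|L-L_0\|$ for every normal $L_0$. Indeed, along the segment from $L_0$ to $L$ the spectrum stays in the discs of radius $\|L-L_0\|$ around the three eigenvalues of $L_0$. By continuity, $L$ has an eigenvalue within $5\|L-L_0\|$ of the leftmost one. In particular, any strain is allowed if the vorticity is small compared with $b$.

The main estimate is the following.

**Lemma 4.3.** *Let $\kappa=\sqrt2-\frac12$. For every invertible matrix $E$ with singular values $\sigma_1\ge\sigma_2\ge\sigma_3$ and every $k\in S^2$,*
$$(\mathcal K+\tfrac92)|Ek|^3\le\tfrac32\sigma_1^3+\kappa\,\sigma_1(\sigma_2^2+\sigma_3^2).$$

*Proof.* We may assume $\sigma_1=1$. Put $M=E^TE$, $T=\operatorname{tr}M$, $x=M(k)$, $y=M(e)$ and $g=e\cdot Mk$. Then $x,y\in(0,1]$ and
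$$M(k_+)=p^2x+uy+2p\sqrt u\,g,\qquad M(k_-)=q^2x+uy-2q\sqrt u\,g. \tag{4.1}$$
We have $\langle y\rangle=\frac12(T-x)$. Since $M^2\le M$, we also have $\langle g^2\rangle=\frac12(|Mk|^2-x^2)\le\frac12x(1-x)$.

Apply the inequality $X^{3/2}\le\frac12(X^2X_0^{-1/2}+XX_0^{1/2})$ with $X=M(k_+)$ and $X_0=p^2x+uy$, and likewise for $k_-$. The terms that are odd in $g$ average to zero. Using $X_0\ge p^2x$ in the term with $g^2$, and the analogous bound for $k_-$, we get
$$\langle M(k_+)^{3/2}+M(k_-)^{3/2}\rangle\le\langle(p^2x+uy)^{3/2}+(q^2x+uy)^{3/2}\rangle+\frac{2u\langle g^2\rangle}{\sqrt x}.$$
The last term is at most $u\sqrt x(1-x)$.

The difference $(p^2x+uy)^{3/2}-(p^2x)^{3/2}$ increases with $x$, is convex in $y$ and vanishes at $y=0$. Hence
$$(p^2x+uy)^{3/2}+(q^2x+uy)^{3/2}\le(p^3+q^3)x^{3/2}+y\,(p^{3/2}+q^{3/2}-p^3-q^3).$$
Here $p^3+q^3=1-3u$, and
$$1-p^{3/2}-q^{3/2}=u\Big(\frac1{1+\sqrt p}+\frac1{1+\sqrt q}\Big)\ge\frac{4u}{2+\sqrt2}.$$
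So the coefficient of $y$ is at most $2\kappa u$. Integrating with respect to $\nu$,
$$(\mathcal K+\tfrac92)|Ek|^3\le\sqrt x+\tfrac12x^{3/2}+\kappa(T-x)\le\tfrac12+x+\kappa(T-x)\le\tfrac32+\kappa(T-1).\qquad∎$$

Combining the lemma with (3.9) and (3.1), we obtain on $S^2$
$$\mathcal L\phi_3\le\Gamma:=\int_0^\infty(\tfrac32\sigma_1^3-\sigma_1^2)\,dt-\int_0^\infty(1-\kappa\sigma_1)(\sigma_2^2+\sigma_3^2)\,dt. \tag{4.2}$$
If $\Gamma<0$, then by continuity $\phi_s$ is a barrier for some $s>3$. The conclusion of Theorem 4.1 then follows from Proposition 3.3.

*Proof of Theorem 4.1.* If $\delta=0$, then $\sigma_1=e^{-ct}$. The first integral in (4.2) vanishes, and $\Gamma<0$ because $\kappa<1$.

In general $\delta\le c/1000$. The sign of $\Gamma$ is unchanged by rescaling $t$, so we may compute with $c=1$ and $\delta\le10^{-3}$. Put $V_t=e^tE_t$. Then $1\le\|V_t\|\le e^{\delta t}$, and
$$\Gamma\le\Gamma_1-\Gamma_2,\qquad\Gamma_1=\frac32\int_0^\infty(\|V_t\|^3-1)e^{-3t}dt,\qquad\Gamma_2=(1-\kappa)\int_0^\infty\sigma_2^2\,dt .$$

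If $c$ is an eigenvalue of $D$, an orthonormal basis that starts with a corresponding eigenvector gives
$$V_t=\begin{pmatrix}1&a_t^T\\0&Q_t\end{pmatrix},\qquad \|\wedge^2V_t\|\ge\|Q_t\|.$$
In this case let $t_0\in(0,\infty]$ be the first time at which $\|Q_t\|=\frac12$. Otherwise two conjugate eigenvalues have real part $c$, so $\|\wedge^2V_t\|\ge1$, and we put $t_0=\infty$.

Since $\|\wedge^2E_t\|=\sigma_1\sigma_2$, in both cases $\sigma_2\ge\frac12e^{-(1+\delta)t}$ for $t<t_0$. Therefore
$$\Gamma_2>0.009\min(t_0,1).$$
If $t_0\ge1$, then $\Gamma_1\le\delta/(2-2\delta)<\Gamma_2$.

Let $t_0<1$, and put $\epsilon=e^{2\delta t_0}-1\le2.01\,\delta t_0$. For $t\le t_0$ we have $\|V_t\|^2\le1+\epsilon$, and hence $|a_t|^2\le\epsilon$. The semigroup property reads
$$a_{t+t_0}^T=a_{t_0}^T+a_t^TQ_{t_0},\qquad Q_{t+t_0}=Q_tQ_{t_0}.$$
It gives $|a_t|^2\le4\epsilon$ and $\|Q_t\|^2\le0.251$ for $t\ge t_0$. For such $t$, the Cauchy–Schwarz inequality yields
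$$|V_t(\xi,z)|^2\le\Big(1+\frac{4\epsilon}{0.749}\Big)(\xi^2+0.749|z|^2)+0.251|z|^2 .$$
So $\|V_t\|^2\le1+11\delta t_0$ and $\|V_t\|^3\le1+17\delta t_0$ for all $t$. We conclude that $\Gamma_1\le0.0085\,t_0<\Gamma_2$. ∎

**Remark 4.4.** The conclusion also holds, for any vorticity, if the traceless symmetric part of $L$ is at least $-\frac b4I$. This includes the range of [4]. Indeed, (3.1) and $|E_t|^2\ge3(\det E_t)^{2/3}$ give $\operatorname{tr}D\ge3b$. Hence $\sigma_1\le e^{-9t/8}$, and $\Gamma\le-1+\frac8{27}(\frac32+2\kappa)<0$.

### 4.2 The cubic tail

**Theorem 4.5.** *Let $B$ satisfy (2.1).*

*(i) There is an absolute constant $C$ such that, for every normal $L$,*
$$G^\zeta(|w|\ge\rho)\le C\zeta^{3/2}\rho^{-3}\qquad(\rho>0).$$

*(ii) Let $S$ be symmetric, with a simple smallest eigenvalue and corresponding eigenvector $e_1$. Let $G_n$ be the profile of unit energy for $L=nS$. As $n\to\infty$,*
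$$G_n\rightharpoonup\frac{2\,dw_1}{\pi(1+w_1^2)^2}\otimes\delta_0(dw_2\,dw_3).$$

*(iii) For each $s>3$, $\int|w|^sdG_n=\infty$ for all large $n$.*

Thus the exponent three cannot be increased in (i) or in Theorem 4.1, for any kernel.

*Proof.* By scaling we take $\zeta=1$. The profile is even by uniqueness. So
$$R(k)=\int\big(\cos(k\cdot w)-1+\tfrac12(k\cdot w)^2\big)\,dG$$
is real, convex and nonnegative. Also $F\ge0$ in (3.4).

(i) Choose coordinates in which $\frac12(D+D^T)=\operatorname{diag}(c_1,c_2,c_3)$, with $c=c_1\le c_2\le c_3$. By normality, $\sigma_i=e^{-c_it}$ and $N=\operatorname{diag}(1/(2c_i))$. Put $\varepsilon=1-1/(2c)=\int_0^\infty(\sigma_2^2+\sigma_3^2)dt$. Since $1-\kappa>1/12$, (4.2) gives
$$\mathcal L\phi_3\le-\tfrac{\varepsilon}{12}|k|^3 .$$
This margin vanishes as $\varepsilon\to0$, so we first cancel the leading part of $F$. We claim that
$$F\le\mathcal L\psi+\varepsilon|k|^4,\qquad \psi=\begin{cases}0&\text{if }\varepsilon\ge1/2,\\ k_1^4/8&\text{if }\varepsilon<1/2.\end{cases} \tag{4.3}$$
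We have $F\le\frac14\int\langle N(k_+)N(k_-)\rangle d\nu\le\frac14|k|^4$, which settles the first case.

In the second case $c_1<c_2$, so $D^Te_1=ce_1$. Let $X$ and $Y$ be the first components of $k_+$ and $k_-$. Then
$$X^4+Y^4-k_1^4=2X^2Y^2-4XYk_1^2,\qquad\langle XY\rangle\le uk_1^2,\qquad 4(\tfrac32-c)\ge4-4\varepsilon .$$
It follows that $\mathcal L\psi\ge\frac14\int\langle X^2Y^2\rangle d\nu-\frac\varepsilon2|k|^4$. On the other hand, $N(k)\le\min(|k|^2,k_1^2+\varepsilon|k|^2)$ gives $N(k_+)N(k_-)\le X^2Y^2+2\varepsilon u|k|^4$. This proves (4.3).

For $\epsilon'>0$ let $\Phi=13\phi_3-\psi+\epsilon'N$. On $0<|k|\le1$ we have $\Phi\ge\epsilon'N$ and $\mathcal L\Phi+F<0$. Suppose that $R>\Phi$ somewhere in the unit ball. Since $R/\Phi\to0$ at the origin, this ratio attains a maximum $\lambda>1$ over the ball at some $k_0\neq0$.

The points $(k_0)_\pm$ lie in the ball, so $\mathcal K(R-\lambda\Phi)(k_0)\le0$. If $|k_0|<1$, or if $|k_0|=1$ and $v(k_0)\cdot k_0<0$, then also $v\cdot\nabla(R-\lambda\Phi)(k_0)\le0$. This gives the contradiction $0=\mathcal LR+F\le\lambda\mathcal L\Phi+F<0$.

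In the remaining case, $|k_0|=1$ and $k_0\cdot Dk_0\le\frac32$. Jensen's inequality gives $|E_tk_0|^2\ge e^{-3t}$, so $\phi_3(k_0)\ge\frac29$. Then $\Phi(k_0)>\frac12\ge R(k_0)$, which is again a contradiction.

Letting $\epsilon'\to0$, we obtain $R\le13\phi_3\le13|k|^3/(3c)$ in the ball. Since $R\le|k|^2/2$ everywhere,
$$0\le R(k)\le9|k|^3\qquad(k\in\mathbb R^3). \tag{4.4}$$
Finally, $\cos y-1+y^2/2\ge6$ for $|y|\ge4$. Hence $6\,G(|w_j|\ge\rho)\le R(4e_j/\rho)$, and (i) follows.

(ii) Here $c_2,c_3\to\infty$, so $c\to\frac12$ and $N\to e_1\otimes e_1$. Every weak limit point of $G_n$ is supported on the first axis, and its transform has the form $\chi(k_1)$. By (4.4), $\chi(\xi)=1-\xi^2/2+O(|\xi|^3)$. By (2.2) we may pass to the limit in (2.3) with test function $\cos(\xi w_1)$. This gives
$$\xi\chi'(\xi)+\int[\chi(p\xi)\chi(q\xi)-\chi(\xi)]\,d\nu=0. \tag{4.5}$$
The transform of the claimed limit is $\chi_0=(1+|\xi|)e^{-|\xi|}$. It has the same expansion at $0$. It solves (4.5), because the bracket equals $u\xi^2e^{-|\xi|}$.

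The function
$$m(s)=\int(p^s+q^s-1+su)\,d\nu$$
is strictly convex and vanishes at $s=2$ and $s=3$. If $\chi\ne\chi_0$, then $|\chi-\chi_0|/|\xi|^{5/2}$ has a positive maximum. The argument for (3.5) then gives $m(5/2)\ge0$, which is false.

(iii) It suffices to treat $3<s<4$, where $m(s)>0$. Put $R_1(\xi)=R(\xi e_1)$. By convexity, $\langle R(k_+)\rangle\ge R(pk)$ and $\langle R(k_-)\rangle\ge R(qk)$. Thus $\mathcal LR\le0$ implies
$$(\tfrac32-c)\,\xi R_1'(\xi)\le\int[R_1(\xi)-R_1(p\xi)-R_1(q\xi)]\,d\nu .$$
For $\xi>0$, both $R_1'$ and the bracket are nonnegative.

If the moment of order $s$ is finite, then $\int_0^\infty R_1\xi^{-1-s}d\xi\in(0,\infty)$ by (3.7). Integrating against $\xi^{-1-s}$ and using Tonelli's theorem gives $s(\frac32-c)\le s-m(s)$. This fails for large $n$, because $c\to\frac12$. ∎

## 5. General matrices: the optimal bound on the amplification

With $E_t$ as in (3.1), define
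$$\Theta(L)=1+\frac{\int_0^\infty|E_t|^2\log\|E_t\|^2\,dt}{\int_0^\infty\|E_t\|^2\,dt}.$$
This number depends only on $L/b$. It is negative when $\delta(L)=0$.

Let $\eta(x)=x\log x$. For $x\in[0,1]$, put $X=p\sqrt x+\sqrt{u(1-x)}\cos\varphi$ and $Y=\sqrt x-X$, and define
$$h(x)=3x+3\eta(x)+\frac3{2b}\int\!\!\int_0^{2\pi}[\eta(X^2)+\eta(Y^2)-\eta(x)]\,\frac{d\varphi}{2\pi}\,d\nu .$$
Set $h_*=\max_{[0,1]}h$ and $\Theta_*=1-h_*$.

**Theorem 5.1.** *Let $B$ satisfy (2.1). Then $0<\Theta_*<1$, and the following hold.*

*(i) If $\Theta(L)\le\Theta_*$, then $L$ is admissible. In particular, $\Theta(L)\le0$ suffices for every kernel.*

*(ii) For every $\epsilon>0$ there is a matrix $L$ with $\Theta(L)<\Theta_*+\epsilon$ that has no profile.*

*(iii) There is $\Theta^*<\infty$, depending only on $B$, such that no matrix with $\Theta(L)\ge\Theta^*$ has a profile.*

For $M\ge0$ and $k\in S^2$, let
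$$J(M,k)=(\mathcal K+\tfrac32k\cdot\nabla)[\eta(M(\cdot))](k).$$
The functions $\eta(|M^{1/2}k|^2)$ are bounded in $\mathcal X$ when $M$ is bounded. So $J$ is continuous, by dominated convergence. By (3.2),
$$J(\lambda M,k)=\lambda J(M,k)+\eta(\lambda)\operatorname{tr}M. \tag{5.1}$$
If $M$ is an orthogonal projection of rank one, then $J(M,k)=h(M(k))$. Differentiating (3.9) and using (5.1), we find
$$H(k):=\partial_r\mathcal L\phi_{2r}(k)\big|_{r=1}=\int_0^\infty J(E_t^TE_t,k)\,dt=\int_0^\infty\|E_t\|^2\Big[\Theta-1+J\Big(\frac{E_t^TE_t}{\|E_t\|^2},k\Big)\Big]dt. \tag{5.2}$$

By a *corrector* we mean a function that is homogeneous of degree two and has a Lipschitz gradient.

**Lemma 5.2.** *(a) If $H+\mathcal L\psi<0$ on $S^2$ for some corrector $\psi$, then $L$ is admissible. If $H+\mathcal L\psi>0$ on $S^2$ for some corrector $\psi$, there is no profile.*

*(b) Let the matrices $L_n^T$ commute with a fixed projection $\Pi$, and let $\int_0^\infty|(I-\Pi)E_t|^2dt\to0$ as $n\to\infty$. Suppose that $H_n+\mathcal L_n\psi_n\to\tilde H$ uniformly on $S^2$ for some correctors $\psi_n$. If $\tilde H<0$ on $S^2\cap\operatorname{ran}\Pi$, then $L_n$ is admissible for large $n$. If $\tilde H>0$ there, then $L_n$ has no profile for large $n$.*

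*Proof.* (a) For $r$ near $1$, the function $\phi=\phi_{2r}+(r-1)|k|^{2r-2}\psi$ is positive on $S^2$. There it satisfies $\mathcal L\phi=(r-1)(H+\mathcal L\psi+o(1))$. Apply Proposition 3.3, with $r>1$ in the first case and $r<1$ in the second.

(b) Let $U_n(k)=\int_0^\infty|(I-\Pi)E_tk|^2dt$. By (3.2), $\mathcal L_nU_n=-|(I-\Pi)k|^2+\operatorname{tr}U_n$ on $S^2$, and $\operatorname{tr}U_n\to0$. Apply (a) to $\psi_n\pm\Lambda U_n$ with a large fixed $\Lambda$. ∎

**Lemma 5.3.** *We have $0<h_*<1$. Every maximum point $x_*$ of $h$ is positive and satisfies $\log(1/x_*)\le\Theta_*$. Moreover, $J(M,k)<h_*$ for every positive definite $M$ with $\|M\|\le1$.*

*Proof.* For any $M\ge0$, (4.1) gives $M(k_+)/p+M(k_-)/q=x+y$. Hence
$$M(k_+)M(k_-)\le4u\Big(\frac{x+y}4\Big)^2\le\Big(\frac{x+y}4\Big)^2. \tag{5.3}$$

*Step 1: the maximum of $h$.* We have $h(1)=3+2\int(p^2\log p+q^2\log q)\,d\nu$. The inequalities $q<\log(1/p)\le q/\sqrt p$ give $3-2\sqrt2\le h(1)<1$. So $h_*>0$, and the first two claims hold if $x_*=1$.

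Suppose that $x_*<1$. Let $j(\tau)=J(a\otimes a,k)$, where $(a\cdot k)^2=x_*$ and $|a|^2=x_*+\tau$. By (5.1),
$$j(\tau)\le(x_*+\tau)h_*+\eta(x_*+\tau),$$
with equality at $\tau=1-x_*$. The lower left derivative of $j$ at that point is therefore at least $h_*+1$.

To bound it from above, write $X=a\cdot k_+=p\sqrt{x_*}+\sqrt{u\tau}\cos\varphi$ and $Y=\sqrt{x_*}-X$. Integration by parts in $\varphi$, followed by (5.3) and Jensen's inequality, gives
$$\partial_\tau\langle\eta(X^2)+\eta(Y^2)\rangle=u\big\langle(6+\log(X^2Y^2))\sin^2\varphi\big\rangle\le u\Big(3+\log\frac{x_*+\tau/4}4\Big).$$
Consequently
$$h_*\le2+\log\frac{1+3x_*}{16}<1 .$$
Since $h_*>0$, this forces $x_*>3/8$. Then $(1+3x_*)/16<x_*/e$, and so $h_*\le1+\log x_*$.

*Step 2: reduction to rank one.* Let $M^1=(Mk)\otimes(Mk)/x$. Its trace is $T_1=|Mk|^2/x\le1$. Passing from $M$ to $M^1$ leaves $x$ and $g$ unchanged, and replaces $y$ by $y_1=g^2/x<y$. Note that $x+y_1\le T_1\le1$ and $x+y\le2$.

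Put $\beta(\tau)=\tau\log(\tau/4)$. By (4.1) and (5.3),
$$\partial_y[\eta(M(k_+))+\eta(M(k_-))]=u[2+\log(M(k_+)M(k_-))]\le2u\,\beta'(x+y).$$
The inequality is strict unless $p=\frac12$. The function $\beta$ is convex, decreases on $[0,1]$ and satisfies $\beta(2)=\beta(1)$. Hence $\beta(x+y)\le\beta(x+y_1)$. Integrating from $y_1$ to $y$, we conclude that
$$J(M,k)<J(M^1,k)=T_1h(x/T_1)+\eta(T_1)\le h_* .\qquad∎$$

*Proof of Theorem 5.1.* If $\Theta\le\Theta_*$, then $H<0$ by (5.2) and Lemma 5.3. If $\Theta\ge\Theta^*:=2+\sup_{\|M\|\le1,\,k\in S^2}|J(M,k)|$, then $H>0$. Lemma 5.2(a) gives (i) and (iii).

For (ii), fix $\Theta_1\in(\Theta_*,\Theta_*+\epsilon)$. By Lemma 5.3, $\theta=\Theta_1-\log(1/x_*)$ is positive. Take a projection $\Pi$ of rank one with $\|\Pi\|^2=1/x_*$. Take a matrix $Z$ with $\|Z\|=1$ and $Z^2=Z\Pi=\Pi Z=0$. For large $\lambda$, put $n=\lambda^2\log(\lambda^2)/(4\theta)$ and consider the semigroup
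$$E_t=e^{-ct}\Pi+e^{-nt}(I-\Pi+n\lambda tZ).$$
The second term tends to zero in $L^2(0,\infty)$ as $\lambda\to\infty$. We can therefore choose $c=c_\lambda\to1/(2x_*)$ such that $\int_0^\infty|E_t|^2dt=1$. Writing $E_t=e^{-tD}$, this is the semigroup (3.1) for $L=D^T-bI$, with $\bar\alpha=0$. Also $\int_0^\infty\|E_t\|^2dt\to1$.

We split the integral $\int|E_t|^2\log\|E_t\|^2dt$ at $t=n^{-1/2}$. For larger times, $E_t=e^{-ct}\Pi+o(1)e^{-t}$, and the contribution tends to $\log(1/x_*)-1$. For smaller times, $E_t=n\lambda te^{-nt}Z+O(1)$, and the contribution is
$$\frac{\lambda^2}{4n}\big(\log\lambda^2+O(1)\big)+O\big((n^{-1/2}+\lambda/n)\log\lambda\big)\to\theta .$$
Hence $\Theta(L)\to\Theta_1$.

The function $\|E\|^2J(E^TE/\|E\|^2,k)$ is continuous and homogeneous of degree two in $E$. So (5.2) and the convergence of $E_t$ in $L^2$ give
$$H\to\Theta_1-1+J(x_*\Pi^T\Pi,k)$$
uniformly on $S^2$. On $\operatorname{ran}\Pi$ the limit equals $\Theta_1-1+h(x_*)>0$. Lemma 5.2(b) completes the proof. ∎

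## 6. Applications to homoenergetic flows

### 6.1 Planar shear and planar compression

A homoenergetic solution has the form $g(t,v-A(I+tA)^{-1}x)$, where $x$ and $v$ now denote position and velocity. Let $A=\pm P$, with $P$ a projection of rank one. Then $A(I+tA)^{-1}=A/(1\pm t)$. Each profile $G$ for $L=A$ gives the exact solution
$$g(t,w)=(1\pm t)^{-1}e^{-3\bar\alpha\tau}G(e^{-\bar\alpha\tau}w),\qquad\tau=\pm\log(1\pm t).$$

For planar compression, $A=-e_1\otimes e_1$. Theorem 4.1 applies for every $b>0$, and Theorem 4.5(ii) describes the rarefied limit $b\to0$.

For planar shear, $L=(Ke_2+e_3)\otimes e_3$. The result of [10, Section 5.2] requires $b$ to be large.

**Corollary 6.1.** *For planar shear with $|K|\le2/5$, the conclusion of Theorem 4.1 holds for every $b>0$.*

*Proof.* Put $a=\sqrt{1+K^2}<1.078$. The matrix $e^{-tL}$ is a convex combination of $I$ and a projection of norm $a$, and its middle singular value is $1$. So $e^{-ct}\le\sigma_1\le ae^{-ct}$ and $\sigma_2=e^{-ct}$. Since $\kappa a<1$, (4.2) gives $c\,\Gamma\le a^3/2+\kappa a/3-1<0$. ∎

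### 6.2 Simple shear

This flow shows that some hypothesis of normality is necessary. For $L=Ke_1\otimes e_2$ we have $|E_t|^2=e^{-2ct}(3+K^2t^2)$. By (3.1), $c\sim(K^2/4)^{1/3}$ as $|K|\to\infty$.

In the variable $\tau=2ct$, the measure $|E_t|^2dt$ tends to $\frac12\tau^2e^{-\tau}d\tau$. Also $\log\|E_t\|^2\ge-\tau+\log(1+K^2\tau^2/(12c^2))$. Hence $\Theta\to\infty$. By Theorem 5.1(iii), there is no profile of finite energy when $|K|/b$ is large.

### 6.3 Strong deformations in a generic direction

Suppose that the eigenvalues of $L_0$ with the smallest real part $\ell$ consist of one simple real eigenvalue or of one nonreal conjugate pair. This holds for almost every $L_0$. Let $\Pi$ be the corresponding spectral projection of $L_0^T$.

The matrix $P_t=e^{-t(L_0^T-\ell)}\Pi$ is constant or periodic in $t$. We denote time averages by a bar, and put
$$\gamma=\overline{|P_t|^2},\qquad W(k)=\gamma^{-1}\overline{|P_tk|^2},\qquad W_\pm=W(k_\pm).$$
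Following [10, Section 5.1.1], let
$$\mathcal H(k)=\int\Big\langle W_+\log\frac{W_+}W+W_-\log\frac{W_-}W-W_+-W_-+W\Big\rangle d\nu .$$
Fix $k_0\in\operatorname{ran}\Pi\setminus\{0\}$ and put $\mathcal I=\overline{\mathcal H(P_tk_0)}$.

**Theorem 6.2.** *For all large $n$, the matrix $nL_0$ is admissible if $\mathcal I<0$, and it has no profile if $\mathcal I>0$.*

*Proof.* For some $\epsilon>0$ we have $E_t=e^{-c_nt}(P_{nt}+O(e^{-\epsilon nt}))$. By (3.1), $2c_n\to\gamma$. By (5.1), (5.2) and periodic averaging, $H_n$ converges uniformly on $S^2$ to
$$H_\infty=\gamma^{-1}\overline{J(P_t^TP_t,k)}-1 .$$

The function $\gamma^{-1}\overline{\eta(|P_tk|^2)}-\eta(W)$ is even and homogeneous of degree two. It depends only on $\Pi k$ and is invariant under $P_t$. It therefore equals $aW$ for some constant $a$. Since $\operatorname{tr}W=1$, (3.2) gives $H_\infty=\mathcal H+\log W+a$ at the points of $S^2$ where $W>0$. The homogeneous extension of degree two is
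$$H_\infty(k)=\mathcal H(k)+|k|^2(\log W(k)+a)-\eta(|k|^2).$$
Along $k=P_tk_0$, the averages of the last two terms cancel by the definition of $a$. So $\overline{H_\infty(P_tk_0)}=\mathcal I$.

In the real case, Lemma 5.2(b) now applies with $\psi_n=0$.

In the complex case, choose a smooth function $\beta$, with the period of $P_t$, such that $H_\infty(P_tk_0)+\beta'(t)$ has the sign of $\mathcal I$ for all $t$. Define a corrector by $\psi(k)=\psi(\Pi k)$ and $\psi(\lambda P_tk_0)=\lambda^2\beta(t)$ for $\lambda\ge0$. Then $\mathcal L_n(\psi/n)$ converges uniformly on $S^2$ to $-(L_0^T-\ell)k\cdot\nabla\psi$. This function equals $\beta'(t)$ at $P_tk_0$. Lemma 5.2(b) applies with $\psi_n=\psi/n$. ∎

## 7. Table of results

| Deformation | Profiles of finite energy |
|---|---|
| $L$ normal, of any size | Unique and attracting, with finite third moment and a universal cubic tail bound |
| $\delta(L)\le b/3000$, or planar shear with $\lvert K\rvert\le2/5$ | Unique and attracting, with finite third moment |
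| Uniaxial compression, $b\to0$ | Converge to $2\pi^{-1}(1+w_1^2)^{-2}$; each moment of order above three is eventually infinite |
| $\Theta(L)\le\Theta_*$ (optimal constant) | Unique and attracting |
| $\Theta(L)\ge\Theta^*$ | None |
| $nL_0$ with $L_0$ generic and $n$ large | Exist if $\mathcal I<0$, none if $\mathcal I>0$ |

## 8. Conclusions

An irrotational strain of any strength produces a self-similar profile of finite energy, and the tail of that profile is never heavier than cubic. The profile can be lost only through the transient amplification caused by a non-normal matrix.

The exponent three and the constant $\Theta_*$ are optimal. The numbers $1/3000$ and $2/5$ have not been optimized. Theorem 5.1 does not decide individual matrices with $\Theta_*<\Theta(L)<\Theta^*$. We have not studied the regularity or the entropy of the profiles.

## References

1. A. Baldassarri, U. Marini Bettolo Marconi, A. Puglisi, Influence of correlations on the velocity statistics of scalar granular gases, *Europhys. Lett.* 58 (2002).
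2. J. D. Biggins, Martingale convergence in the branching random walk, *J. Appl. Probab.* 14 (1977).
3. A. V. Bobylev, The method of the Fourier transform in the theory of the Boltzmann equation for Maxwell molecules, *Dokl. Akad. Nauk SSSR* 225 (1975). See also [7].
4. A. V. Bobylev, On a class of self-similar solutions of the Boltzmann equation, arXiv:2111.00872.
5. A. V. Bobylev, C. Cercignani, I. M. Gamba, On the self-similar asymptotics for generalized nonlinear kinetic Maxwell models, *Comm. Math. Phys.* 291 (2009).
6. A. V. Bobylev, A. Nota, J. J. L. Velázquez, Self-similar asymptotics for a modified Maxwell–Boltzmann equation in systems subject to deformations, *Comm. Math. Phys.* 380 (2020).
7. A. V. Bobylev, The theory of the nonlinear spatially uniform Boltzmann equation for Maxwell molecules, *Soviet Sci. Rev. C* 7 (1988).
8. R. Duan, S. Liu, The Boltzmann equation for uniform shear flow, *Arch. Ration. Mech. Anal.* 242 (2021).
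9. W. Feller, *An Introduction to Probability Theory and Its Applications*, Vol. II, 2nd ed., Wiley, 1971.
10. R. D. James, A. Nota, J. J. L. Velázquez, Self-similar profiles for homoenergetic solutions of the Boltzmann equation: particle velocity distribution and entropy, *Arch. Ration. Mech. Anal.* 231 (2019). Numbering as in arXiv:1710.03653.
11. B. Kepka, Self-similar profiles for homoenergetic solutions of the Boltzmann equation for non-cutoff Maxwell molecules, arXiv:2103.10744.
12. A. Nota, J. J. L. Velázquez, Non Maxwellian long-time asymptotics for homoenergetic Boltzmann flows under strong shear, arXiv:2605.27695.
13. L. Pareschi, G. Toscani, Self-similarity and power-like tails in nonconservative kinetic models, *J. Stat. Phys.* 124 (2006).
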